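\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ind}{\mathbf{1}}

\title{Geometric Block Denoising: Exact Minimax Rates in Nearly Linear Time, and the Cost of Touching Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how accurately a piecewise smooth image can be denoised with a given amount of computation. The image has $C^\alpha$ regions and $C^\beta$ edges, and is observed at $n$ random points in dimension $d$ under sub-Gaussian noise. When the edges meet transversally, we construct a block estimator that attains the minimax rate without any logarithmic loss, adapts to $\alpha$ and $\beta$ up to any prescribed order, and runs in time $O(n\log^2 n)$. Corners, junctions and vanishing contrast are allowed. When the edges of a planar image may touch or run arbitrarily close to each other, accuracy has a computational price. For $2/3\le\rho<1$ and enough smoothness, the risk $n^{-\rho}$ is attainable in time $n^{c(\rho)}$, up to logarithmic factors, where $c(\rho)=\sum_{k\ge0}(\rho-k(1-\rho))_+$. We prove that $c(\rho)$ is the exact exponent of the statistical query complexity. In particular, with a nearly linear number of queries, the exponent of the curvelet rate $n^{-2/3}$ cannot be improved, however smooth the edges are.
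\end{abstract}

\section{Introduction}

We observe $n$ independent and identically distributed pairs
\begin{equation}\label{model}
(X_i,Y_i),\qquad Y_i=f(X_i)+\xi_i,\qquad i=1,\dots,n,
\end{equation}
where $X_i$ is uniform on $[0,1)^d$ and the unknown image $f$ satisfies $|f|\le1$. The law of the noise is unknown. We only assume that $\E(e^{t\xi_i}\mid X_i)\le e^{\sigma^2t^2/2}$ for all real $t$, with $\sigma$ known. The risk of an estimator is $R(\widehat f,f)=\E\|\widehat f-f\|^2$, with the norm of $L^2([0,1)^d)$. For images that are $C^\alpha$ away from $C^\beta$ edges, the minimax rate is
\begin{equation}\label{rate}
\varepsilon_n=n^{-2\alpha/(2\alpha+d)}+n^{-\beta/(\beta+d-1)};
\end{equation}
see \cite{KT}. As in that reference, the design is random. On a Cartesian grid, an edge can move between two rows without changing the data, so the risk is at least of order $n^{-1/d}$ for every $\beta$.

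One would like a denoiser that attains \eqref{rate} exactly, does not need to know the smoothness, and costs about as much as a fast transform. This paper asks when these three requirements are compatible.

\subsection{The one-dimensional case}
For $d=1$ they are compatible. Term-by-term wavelet thresholding \cite{DJ} is fast and adaptive but loses a logarithmic factor. Block thresholding \cite{HKP,Cai} removes the loss over H\"older classes, also in the presence of jumps, by pooling neighboring coefficients. A jump affects only a few coefficients per scale, so there is no geometry to estimate.

\subsection{The multi-dimensional case}
For $d\ge2$ the edges are themselves nonparametric objects. The estimators of \cite{KT,MT} attain exact rates for known smoothness, by searching over nets of boundaries. Curvelet thresholding \cite{CD02,CD04} attains $n^{-2/3}$ up to logarithmic factors when $d=\alpha=\beta=2$. Chesneau, Fadili and Starck \cite{CFS} extended Stein block thresholding to such frames. They removed the logarithm on part of a scale of coefficient spaces, but not for images with edges, and they proposed to study blocks whose shape and size follow the geometry.

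Wedgelets and platelets \cite{Wedge,WN} adapt to edges of smoothness $\beta\le2$ with a logarithmic loss. Their computation can be shortened by a coarse preliminary fit \cite{CWN}. Bandlets \cite{DLM} handle higher smoothness, again with a logarithmic loss, in a polynomial time whose exponent grows with the order of the method. Surflets \cite{CWBB} give optimal approximation and coding rates in any dimension. The risk bounds for Bayesian boundary estimators \cite{LG} and neural networks \cite{IF} contain logarithmic factors and do not bound the running time. More recently, Cuvelle-Magar and Mallat \cite{CM} proposed a scattering denoiser and conjectured that it reaches the minimax exponent for smoothness up to $2$. To our knowledge, no estimator has been shown to attain \eqref{rate} in nearly linear time, even for $d=\alpha=\beta=2$.

\subsection{Contributions}
The answer depends on how the edges meet.

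\emph{Transversal edges.} In every dimension, and up to any prescribed order of smoothness, one estimator attains \eqref{rate} adaptively in time $O(n\log^2n)$ (Theorem \ref{minimax}). This follows from an oracle inequality that holds for every bounded image (Theorem \ref{oracle}). The main step is an explicit description of the $L^2$ distance between piecewise polynomials with curved edges. It remains valid when the contrast vanishes, and it allows a block to be fitted in one pass over its data, at the parametric rate.

\emph{Touching edges.} For $d=2$ we then drop transversality, which allows cusps and arbitrarily thin bands. We give an estimator with risk $n^{-\rho}$ and running time $n^{c(\rho)}$, up to logarithmic factors. We also prove matching upper and lower bounds on the number of statistical queries (Theorem \ref{frontier}). For an integer smoothness $\beta\ge2$, reaching the minimax exponent takes $n^{\beta/2+o(1)}$ queries. Thus $C^2$ is exactly the highest smoothness that a nearly linear number of queries can exploit. The lower bound is unconditional in the query model; it is not a lower bound on the running time of arbitrary algorithms.

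Running times count operations on real numbers, including integer parts, elementary functions and uniform random draws.

\subsection{Organization of the paper}
Section \ref{single} treats a single block. Section \ref{multi} assembles the blocks and states the minimax theorem. Section \ref{touch} deals with touching edges, and Section \ref{concl} lists what remains open. All proofs are in the appendix.

\section{The single-block estimator}\label{single}

Fix $d\ge2$ and a degree $r\ge1$. Let $U=[-1,1]^d$, and let $\|\cdot\|_U$ be the $L^2$ norm for the uniform probability on $U$. For a polynomial $P$, write $[P]$ for the sum of the absolute values of its coefficients. The vector $u$ without its $i$th coordinate is denoted by $u_{-i}$.

A \emph{local model} $g$ is specified by polynomials $P_s(u)$, $s\in\{-1,1\}^d$, and $\gamma_i(u_{-i})$, $1\le i\le d$, all of degree at most $r$, with $[P_s]\le2$ and $[\gamma_i]\le1/2$. Its values are
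\[
g(u)=P_{s(u)}(u),\qquad s_i(u)=\sign\big(u_i-\gamma_i(u_{-i})\big).
\]
It has $d$ curved edges. The polynomials on the two sides of an edge may coincide, so smooth patches, single edges and corners are included.

Let $\mathcal J_i$ be the set of jumps $P_s-P_{s'}$, where $s$ and $s'$ differ only in coordinate $i$. Expand each jump around the $i$th edge, and put
\[
J(u)=\sum_{k=0}^rJ_k(u_{-i})\big(u_i-\gamma_i(u_{-i})\big)^k,\qquad
\omega_i(t)=\max_{J\in\mathcal J_i}\ \max_{0\le k\le r}\,[J_k]\,t^{k+1/2}.
\]
The next lemma shows that $\omega_i(t)$ measures the effect of moving the $i$th edge by $t$.

\begin{lemma}\label{metric}
There is $C_1=C_1(d,r)$ such that any two local models satisfy
\[
C_1^{-1}D(g,g')\le\|g-g'\|_U\le C_1D(g,g'),\qquad
D(g,g')=\max\Big\{\max_s\,[P_s-P'_s],\ \max_i\,\omega_i([\gamma_i-\gamma'_i])\Big\},
\]
where the functions $\omega_i$ are those of $g$.
\end{lemma}

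Given $g$ and $\varrho>0$, let $t_i$ be the largest $t\le1$ with $\omega_i(t)\le C_1\varrho$. Fix $\zeta\in(0,1/2)$ and finite $\zeta$-nets of the unit balls of the two polynomial spaces, for the norm $[\cdot]$. The list $\mathcal C(g,\varrho)$ consists of the local models with parameters
\[
P'_s=\pi_2(P_s+C_1\varrho\,z_s),\qquad \gamma'_i=\pi_{1/2}(\gamma_i+t_iz_i).
\]
Here $z_s$ and $z_i$ range over the nets, and $\pi_a$ is the radial retraction onto the ball of radius $a$. The length of the list does not depend on $g$ or $\varrho$.

\begin{lemma}\label{list}
One can choose $\zeta$ and $C_2$, depending only on $d$ and $r$, so that the following statements hold for the norm $\|\cdot\|_U$.
\begin{itemize}
\item[(a)] Every member of $\mathcal C(g,\varrho)$ is within $C_2\varrho$ of $g$.
\item[(b)] Every local model within $\varrho$ of $g$ is within $\varrho/16$ of a member of $\mathcal C(g,\varrho)$.
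\end{itemize}
\end{lemma}

Suppose that we have $m$ observations of the form \eqref{model}, with design uniform on $U$. If $m<4$, set $\widehat g=0$. Otherwise, let $N=\lfloor\log_4m\rfloor$ and $\varrho_k=2^{1-k}$, and start from the model $g_0$ whose parameters are all zero. For $k=0,\dots,N-1$, take the next $2^{N+k}$ unused observations. Let $g_{k+1}$ be the member of $\mathcal C(g_k,\varrho_k)$ with the smallest residual sum of squares on them. Return $\widehat g=g_N$. Fewer than $4^N\le m$ observations are used.

\begin{proposition}\label{local}
The estimator $\widehat g$ takes time $O(m+1)$. For every measurable $f$ with $|f|\le1$,
\[
\E\|\widehat g-f\|_U^2\le C\Big(\inf_g\|g-f\|_U^2+\frac1{m+1}\Big),
\]
where the infimum is over local models and $C=C(d,r,\sigma)$.
\end{proposition}

Descent through local nets appears in Neykov's estimator \cite{Ney}, which builds on the work of Le Cam and Birg\'e, and in nearest neighbor search \cite{KL}. Here Lemma \ref{list} makes each step explicit and of bounded size. The geometric allocation of fresh observations avoids a logarithmic factor in both the risk and the time.

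\section{The multi-dimensional block estimator}\label{multi}

\subsection{The smoothness class}
We extend $f$ periodically and work on the torus. The norm $\|\cdot\|_{C^\alpha}$ is the maximum of the sup norms of the derivatives of order at most $\lceil\alpha\rceil-1$ and of the H\"older seminorms, of exponent $\alpha-\lceil\alpha\rceil+1$, of the highest ones. Consider representations
\begin{equation}\label{rep}
f(x)=f_{s(x)}(x),\qquad s(x)=(\sign\phi_1(x),\dots,\sign\phi_K(x)),
\end{equation}
valid almost everywhere on a ball, with $\|f_s\|_{C^\alpha}\le M$ and $\|\phi_i\|_{C^\beta}\le M$ on that ball. Throughout, $\alpha>0$, $\beta>1$, and $M\ge4$ is an integer.

We say that $f\in\mathcal F(\alpha,\beta,M)$ if $|f|\le1$ and there is a set $\Sigma$ of at most $M$ points with the following property. For each $x\notin\Sigma$, on the ball of center $x$ and radius
\[
\nu(x)=\min\{1,\operatorname{dist}(x,\Sigma)\}/M,
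\]
there is a representation \eqref{rep} with $K=d$ in which the inverse Jacobian matrix of $\phi=(\phi_1,\dots,\phi_d)$ has operator norm at most $M$.

Away from $\Sigma$, the edges therefore look like parts of coordinate hyperplanes after a smooth change of variables. The set $\Sigma$ allows other singular points, such as triple junctions in the plane. The class contains the usual cartoon images with a uniformly regular interior contour; the faces of the cube simply count as edges. No lower bound on the contrast is imposed.

\subsection{The estimator}
Split the sample into two halves. Consider the dyadic cubes $Q$ of levels $0,\dots,j_*=\lceil d^{-1}\log_2n\rceil$, with center $x_Q$ and side $h_Q$. For a matrix $L$, let $\|L\|$ be the largest absolute value of its entries. Fix an integer $\Lambda\ge1$.

A \emph{label} of $Q$ is either $0$ or an invertible integer $d\times d$ matrix $L$ such that
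\[
\|L\|\le\Lambda,\qquad 2d\|L\|h_Q<1,\qquad Q\subset W(Q,L):=x_Q+h_QLU.
\]
The parallelepiped $W(Q,L)$ is our block. For each nonzero label, apply Section \ref{single} to the observations of the first half that fall in this block, in the coordinates $u$. Call the result $\widehat g_{Q,L}$, and put $\widehat g_{Q,0}=0$.

A partition $\mathcal P$ into dyadic cubes, with labels $(L_Q)$, defines the function $g=\sum_{Q\in\mathcal P}\widehat g_{Q,L_Q}\ind_Q$. The estimator $\widehat f$ is the function of this form that minimizes
\begin{equation}\label{crit}
\sum_{i\in\text{second half}}(Y_i-g(X_i))^2+\lambda_*\sum_{Q\in\mathcal P}3d^2\log(2+\|L_Q\|),\qquad\lambda_*=36+8\sigma^2.
\end{equation}
The criterion is additive over cubes, so it is minimized by pruning the tree from the bottom, as in \cite{CART}.

\subsection{Minimax theorem}
For $L\ne0$, let $a(Q,L)$ be the infimum of $\int_{W(Q,L)}(f-g)^2$ over local models $g$ transported to the block. Let $a(Q,0)=\int_Qf^2$.

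\begin{theorem}\label{oracle}
The estimator $\widehat f$ takes time $O(\Lambda^{d^2+d}\,n\log n)$. For every measurable $f$ with $|f|\le1$,
\[
R(\widehat f,f)\le C\min_{\mathcal P,(L_Q)}\ \sum_{Q\in\mathcal P}\Big(a(Q,L_Q)+\frac{\log(2+\|L_Q\|)}n\Big),\qquad C=C(d,r,\sigma).
\]
\end{theorem}

A block of bounded eccentricity and size comparable to $Q$ costs $O(1/n)$, although its edges have been estimated. Selecting among polynomially many edges with the usual penalty would cost $(\log n)/n$.

\begin{theorem}\label{minimax}
Take $\Lambda=\lceil(\log n)^{1/(d^2+d)}\rceil$, so that $\widehat f$ takes time $O(n\log^2n)$. For all $0<\alpha\le r+1$, $1<\beta\le r+1$ and $M$, there is $C$ such that, for $n$ large enough,
\[
\sup_{f\in\mathcal F(\alpha,\beta,M)}R(\widehat f,f)\le C\big(n^{-2\alpha/(2\alpha+d)}+n^{-\beta/(\beta+d-1)}\big).
\]
For standard Gaussian noise and $M$ large enough, no estimator has a maximal risk of smaller order.
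\end{theorem}

\subsection{On the choice of the parameters}
The estimator uses none of $\alpha$, $\beta$ and $M$. The degree $r$ plays the role of the number of vanishing moments of a wavelet. It affects the constant in the running time but not the exponent. The proof only requires $\Lambda\ge\Lambda_0(d,M)$. If a bound on $M$ is known, $\Lambda$ can be constant and the time is $O(n\log n)$.

\section{Application to images with touching edges}\label{touch}

\subsection{The class and the query model}
Let $d=2$. We say that $f\in\mathcal G(\beta,M)$ if $|f|\le1$ and, on every ball of radius $1/M$, it has a representation \eqref{rep} with $\alpha=\beta$, $K\le M$ and $|\nabla\phi_i|\ge1/M$. Each edge is regular, but nothing is assumed about their relative positions.

A \emph{query procedure} chooses functions $\psi(x,y)$ one after another, each with finite variance under every image in the class. For each of them, an oracle returns a number within
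\[
\sqrt{\operatorname{Var}_f\psi(X,Y)/n}
\]
of $\E_f\psi(X,Y)$. This tolerance is the standard error of the empirical mean. The procedure may be randomized, may adapt to earlier answers, and has unlimited computing power. Its risk is the worst one over all valid oracles.

This is a version of the statistical query model \cite{Kearns}, with an oracle at least as accurate as the oracle VSTAT$(n)$ of \cite{FGRVX}. Taking $\psi(x,y)=y\varphi(x)$ gives the coefficient of an arbitrary atom $\varphi$. The model thus covers transform methods, with any dictionary and any shrinkage rule, whose guarantees rely only on the coefficients being accurate to within the noise level.

\subsection{The trade-off between risk and computation}
Set
\[
c(\rho)=\sum_{k\ge0}\big(\rho-k(1-\rho)\big)_+ .
\]

\begin{theorem}\label{frontier}
Let $2/3\le\rho<1$ and $\beta=\rho/(1-\rho)$. The following statements hold for $n$ large enough, with $C$ independent of $n$.
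\begin{itemize}
\item[(i)] For every $M$, there is a randomized estimator with running time at most $n^{c(\rho)}(\log n)^C$ and risk at most $n^{-\rho}(\log n)^C$ on $\mathcal G(\beta,M)$. There is also a query procedure with this risk that makes at most $n^{c(\rho)}(\log n)^C$ queries.
\item[(ii)] Let the noise be standard Gaussian. There is $M=M(\rho)$ such that every query procedure making at most $n^{c(\rho)}(\log n)^{-C}$ queries has risk at least $n^{-\rho}/8$ at some $f\in\bigcap_{\beta'>1}\mathcal G(\beta',M)$.
\end{itemize}
\end{theorem}

The function $c$ is continuous, increasing and piecewise linear. For integer $\beta$ it satisfies $c(\beta/(\beta+1))=\beta/2$. For example:
\[
\begin{array}{c|cccc}
\text{risk}&n^{-2/3}&n^{-3/4}&n^{-4/5}&n^{-5/6}\\\hline
\text{number of queries}&n&n^{3/2}&n^{2}&n^{5/2}
\end{array}
\]
With $n^{1+o(1)}$ queries, the risk is at least $n^{-2/3-o(1)}$ at every smoothness. The hard images are thin bands between two parallel polynomial curves.

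\subsection{The estimator}\label{tubes}
Here $\rho$ and $M$ are given. Let $r=\lceil\beta\rceil-1$, let $h$ be the largest power of $2$ not exceeding $n^{-1/(\beta+1)}$, and let $\delta=h^\beta$. Then
\begin{equation}\label{scales}
h\delta\asymp\frac1n,\qquad\delta\asymp n^{-\rho},\qquad\prod_{k=0}^r\frac{h^k}\delta\asymp n^{c(\rho)}.
\end{equation}
A \emph{cell} is a dyadic square $Q$ of side $h$. Use orthonormal coordinates $(u,v)$ centered at $x_Q$ and rotated by one of the angles $\pi l/(2M+1)$, $0\le l\le2M$. A \emph{tube} of $Q$ is a set of area at least $h\delta$ of the form
\[
\{u\in I,\ \ jw\le v-p(u)<(j+1)w\},\qquad p(u)=w\sum_{k=1}^rc_k(u/h)^k .
\]
Here $I$ is a dyadic subinterval of $[-h,h]$, and the thickness $w\in\{\delta,2\delta,4\delta,\dots\}$ is at most $h$. The integers $c_k$ and $j$ satisfy $|c_k|\le Ah^k/w$ and $|j|\le(rA+2)h/w$, where $A=A(\beta,M)$ is large. All tubes of $Q$ lie in a concentric disc $Q^*\supset Q$ of radius $O(h)$. Similar polynomial strips are used for detection in \cite{ADH,AEL}.

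The blocks are now the tubes and the dyadic squares of side at least $h$. For a block $T$, let $\|\cdot\|_T$ be the unnormalized $L^2(T)$ norm, and let $\Pi_T$ be the orthogonal projection onto polynomials of degree at most $r$. Estimate the coefficients of $\Pi_Tf$ in an orthonormal basis by empirical means over the first half of the sample. This gives a polynomial $\widehat P_T$. Put $\tau=C_3(\log n)/\sqrt n$, and let $C_3,C_4$ be large constants.

\paragraph{Testing.} Let $\lambda\in\{1,2,4,\dots\}$. A cell $Q$ is \emph{$\lambda$-flagged} if $\|\widehat P_T-\widehat P_Q\|_T>C_4\tau$ for one of its tubes of thickness at least $\lambda\delta$.

\paragraph{Searching.} Testing every cell would be too slow. For each $\lambda\le h/\delta$, explore the dyadic tree from its root. At a visited square of side $\ell$, test $\lambda\ell/h$ of its cells, drawn independently and uniformly. If one is $\lambda$-flagged, visit the four children, or \emph{retain} the square if it is a cell. Otherwise abandon the square. The idea of detecting an edge from a small part of the image and then following it appears in \cite{HNAGB}.

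\paragraph{Combining.} Let $\mathcal T$ consist of the dyadic squares of side at least $h$ and the tubes of the retained cells. These blocks overlap. We combine them by the specialist method of \cite{FSSW}, with Vovk's forecaster \cite{Vovk} in each block; this combination was used for rectangles in \cite{CG}.

Clip the responses of the second half to $[-b,b]$, where $b=1+2\sigma\sqrt{\log n}$, and call them $\widetilde Y_i$. Let $z_T(x)$ be the vector of monomials of degree at most $r$, in coordinates centered and scaled to $T$ for a square, and to $Q^*$ for a tube of $Q$. Its entries are bounded by $1$ on $T$. Read the observations in order. At $x\in T$, the block $T$ predicts
\[
z_T(x)^\top\Big(\mathrm{Id}+z_T(x)z_T(x)^\top+\sum_jz_T(X_j)z_T(X_j)^\top\Big)^{-1}\sum_j\widetilde Y_jz_T(X_j),
\]
clipped to $[-b,b]$. The sums run over the earlier observations in $T$. Call this prediction $p_{T,i}(x)$ before observation $i$.

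Every block starts with weight $1$. Let $\widehat f_i(x)$ be the weighted mean of the predictions of the blocks containing $x$. After observation $i$, multiply the weight of each $T\ni X_i$ by
\[
\exp\Big(\frac{(\widetilde Y_i-\widehat f_i(X_i))^2-(\widetilde Y_i-p_{T,i}(X_i))^2}{8b^2}\Big).
\]
The output is $\widehat f_i$ for a uniformly chosen index $i$. If the time allowed in Theorem \ref{frontier} is exceeded, the output is $0$.

\section{Conclusion}\label{concl}
For transversal edges, exact minimax rates, adaptation and nearly linear time are compatible in every dimension and at every order of smoothness. For touching edges in the plane, $c(\rho)$ gives the exact exponent of the query complexity.

Several questions remain. The lists of Section \ref{single} have bounded but large size, and we make no claim about practical speed. Blurred edges, which bandlets handle, are not treated. We do not know the analogue of $c(\rho)$ for $d\ge3$, nor whether an algorithm outside the query model can have a smaller time exponent.

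\appendix
\section*{Appendix: Proofs}
The positive constants $c$ and $C$ may change from line to line and never depend on $n$. We write $a\lessapprox b$ for $a\le(\log n)^Cb$. In the proofs of Theorems \ref{minimax} and \ref{frontier}, $n$ is assumed large.

\section{Proof of Theorem \ref{oracle}}
We use the following standard selection inequality (compare \cite{BBM}), proved in the next section.

\begin{lemma}\label{select}
Take $m$ observations of the form \eqref{model} and a fixed finite family of functions bounded by $2$, with weights satisfying $\sum_ge^{-w(g)}\le1$. Let $\widetilde g$ minimize $\sum_i(Y_i-g(X_i))^2+\lambda_*w(g)$. For $x>0$, with probability at least $1-2e^{-x}$,
\[
\|\widetilde g-f\|^2\le\min_g\Big(3\|g-f\|^2+\frac{2\lambda_*w(g)}m\Big)+\frac{4\lambda_*x}m .
\]
The same holds on $U$ with the norm $\|\cdot\|_U$.
\end{lemma}

\textbf{The risk.} We have
\[
\sum_{L\in\mathbb Z^{d\times d}}(2+\|L\|)^{-3d^2}\le\Big(\sum_{k\in\mathbb Z}(2+|k|)^{-3}\Big)^{d^2}\le\frac14 .
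\]
The tree of a partition $\mathcal P$ has at most $2|\mathcal P|$ nodes and has a prefix code with one bit per node. Hence $\sum_{\mathcal P}4^{-|\mathcal P|}\le1$, and the weights in \eqref{crit} are admissible. Apply Lemma \ref{select} conditionally on the first half, and integrate over $x$. For every fixed labeled partition,
\[
R(\widehat f,f)\le C\sum_{Q\in\mathcal P}\Big(\E\int_Q(\widehat g_{Q,L_Q}-f)^2+\frac{\log(2+\|L_Q\|)}n\Big).
\]
The number $m$ of observations of the first half in $W=W(Q,L)$ is binomial, so $\E(m+1)^{-1}\le C/(n|W|)$. Given $m$, these observations are independent with uniform design on $W$. Proposition \ref{local} therefore gives
\[
\E\int_Q(\widehat g_{Q,L}-f)^2\le C\big(a(Q,L)+1/n\big).
\]
This also holds for $L=0$, and the risk bound follows.

\textbf{The running time.} Each level has at most $2^dn$ cubes, and the data can be sorted into them in time $O(n)$. A block meets $O(\Lambda^d)$ cubes of its level, and for a fixed label each cube meets $O(\Lambda^d)$ blocks. By Proposition \ref{local}, one level and one label take time $O(\Lambda^dn)$. There are $O(\log n)$ levels and $O(\Lambda^{d^2})$ labels. Evaluating \eqref{crit} on each cube and pruning take no longer. \qed

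\section{Proof of Lemma \ref{select}}
Put $\eta=1/\lambda_*$ and $\Delta=g(X)-f(X)$, so that $|\Delta|\le3$. The excess loss is
\[
\ell_g=(Y-g(X))^2-(Y-f(X))^2=\Delta^2-2\xi\Delta .
\]
Since $2\sigma^2\eta\le1/4$ and $\eta\Delta^2\le1/4$,
\[
\E(e^{\eta\ell_g}\mid X)\le e^{5\eta\Delta^2/4}\le1+\tfrac32\eta\Delta^2,\qquad
\E(e^{-\eta\ell_g}\mid X)\le e^{-3\eta\Delta^2/4}\le1-\tfrac12\eta\Delta^2 .
\]
Let $S_g$ be the sum of the $m$ excess losses, and let $g^\circ$ attain the minimum in the statement. By Markov's inequality and a union bound, each of the following events has probability at least $1-e^{-x}$:
\[
S_g\ge\tfrac m2\|g-f\|^2-\lambda_*(w(g)+x)\ \text{ for all }g;\qquad
S_{g^\circ}\le\tfrac{3m}2\|g^\circ-f\|^2+\lambda_*x .
\]
Combine them with $S_{\widetilde g}+\lambda_*w(\widetilde g)\le S_{g^\circ}+\lambda_*w(g^\circ)$. \qed

\section{Proof of Theorem \ref{minimax}}
Fix $f\in\mathcal F(\alpha,\beta,M)$. Cover the complement of $\Sigma$ by balls $B(x_a,\nu(x_a)/2)$, with $O(1)$ balls for each dyadic range of radii. Such a cover is obtained from a maximal $2^{-k-3}$-separated subset of each set $\{2^{-k-1}<\nu\le2^{-k}\}$. Fix a representation \eqref{rep} on each ball $B(x_a,\nu(x_a))$.

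We shall choose constants $R_0$, $C_0$ and $h_0$, in this order. A cube $Q$ of side $h$ is \emph{regular} if $h\le h_0$ and $\nu(x_Q)\ge C_0h$. Attach to it a ball of the cover containing $x_Q$, with its representation. Since $\nu$ is $1/M$-Lipschitz, this ball satisfies $\nu(x_a)\ge C_0h/2$. A regular cube is \emph{cut} if $|\phi_i(x_Q)|\le8^dR_0h$ for some $i$.

\textbf{Approximation on a regular cube.} For $R\in\{R_0,8R_0,\dots,8^dR_0\}$, put $b=\phi(x_Q)/(hR)$. Each index $i$ satisfies $1/4<|b_i|<2$ for at most one of these $d+1$ values. Choose $R$ for which no index does. Let $L$ be the entrywise rounding of $R\,D\phi(x_Q)^{-1}$. Then $\|L\|\le\Lambda_0:=8^dR_0M+1$. For $C_0$ large, the block $W(Q,L)$ lies in the ball on which the representation holds. On $U$,
\[
\frac{\phi(x_Q+hLu)}{hR}=b+u+e(u),\qquad e(0)=0,\qquad\sup_U|De|\le\frac CR+C(hR)^{\min(\beta,2)-1},
\]
with $C=C(d,M)$. Take $R_0=R_0(d,M)$ large and $h_0$ small. Then $e$ and $De$ are smaller than any prescribed constant depending on $d$. Moreover $L^{-1}=O(1/R)$, so $L$ is a label of $Q$ once $\Lambda\ge\Lambda_0$.

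If $|b_i|\ge2$, then $\phi_i$ has constant sign on the block, and we take $\gamma_i=0$. This is the case for every $i$ when $Q$ is not cut.

If $|b_i|\le1/4$, the zero set of $\phi_i$ in the block is a graph over $u_{-i}$, and $\phi_i$ is positive above it. In the coordinates $hRu$, the implicit function theorem bounds the $C^\beta$ norm of this graph by a constant. In the coordinates $u$, its Taylor polynomial $\gamma_i$ of degree $\lceil\beta\rceil-1\le r$ therefore has uniform error at most $Ch^{\beta-1}$. The constant coefficient of $\gamma_i$ is close to $-b_i$, the linear ones are small, and the others are $O(h)$. Hence $[\gamma_i]\le1/2$.

For a sign vector $s$, replace the coordinates with $|b_i|\ge2$ by the constant signs of the corresponding $\phi_i$, and call the result $\widetilde s$. Let $P_s$ be the Taylor polynomial of $f_{\widetilde s}$ of degree $\lceil\alpha\rceil-1\le r$, in the coordinates $u$. Its uniform error is at most $Ch^\alpha$. The function $f_{\widetilde s}$ equals $f$ on a corner of the block, so $[P_s]\le1+Ch^{\min(\alpha,1)}\le2$. We have constructed a local model, and
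\begin{equation}\label{approx}
a(Q,L)\le Ch^{d+2\alpha}+Ch^{d+\beta-1}\ind_{\{Q\text{ is cut}\}} .
\end{equation}

\textbf{The number of cut cubes.} The gradients $\nabla\phi_i$ are uniformly continuous and have norm at least $1/M$. Thus $B(x_a,3\nu(x_a)/4)$ is covered by $O(1)$ balls on each of which one directional derivative of $\phi_i$ is at least $1/(2M)$. Its intersection with $\{|\phi_i|\le Ch\}$ has volume at most $Ch\,\nu(x_a)^{d-1}$. Summing over $a$ and $i$ shows that there are at most $Ch^{1-d}$ cut cubes of side $h$.

\textbf{The partition.} Put $h_1=n^{-1/(2\alpha+d)}$ and $h_2=n^{-1/(\beta+d-1)}$; both are at least $2^{-j_*}$. Starting from the root, split a cube of level less than $j_*$ if its side exceeds $h_1$, if it is not regular, or if it is cut and its side exceeds $h_2$. A nonregular cube of side $h\le h_1$ is within $Ch$ of $\Sigma$, so there are $O(1)$ of them per level. The resulting partition satisfies
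\[
|\mathcal P|\le C\big(h_1^{-d}+h_2^{1-d}+\log n\big)\le Cn\varepsilon_n .
\]
Each regular leaf has $a(Q,L)\le C/n$ by \eqref{approx}. Each other leaf has level $j_*$, so $a(Q,0)\le1/n$. Theorem \ref{oracle} gives $R(\widehat f,f)\le C\varepsilon_n$.

\textbf{The lower bound.} This is the classical argument \cite{KT}. For $M$ large, the class contains two hypercubes of functions. The first is generated by $ch_1^{-d}$ disjoint smooth bumps of width $h_1$ and height $ch_1^\alpha$. The second consists of indicators of the slab $\{1/4<x_d<1/2\}$, with its upper face modified by any subset of $ch_2^{1-d}$ disjoint bumps of width $h_2$ and height $ch_2^\beta$. Switching one bump changes the image by a function of squared norm of order $1/n$. The corresponding Kullback--Leibler divergence is bounded. Assouad's lemma gives a risk of at least $c(h_1^{-d}+h_2^{1-d})/n=c\varepsilon_n$. \qed

\section{Proof of Proposition \ref{local}}
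Each list is built in bounded time, and each observation is compared with a bounded number of models. This gives the running time.

For the risk we may assume $m\ge4$. Fix a local model $g^*$ and put $a=\|g^*-f\|_U$. Let $k_0$ be the first $k$ such that $\varrho_k<16a$ or $k=N$. Let $\kappa$ be the first $k<k_0$ such that $\|g_{k+1}-g^*\|_U>\varrho_{k+1}$, and put $\kappa=k_0$ if there is none. Since $\|g_0-g^*\|_U\le2=\varrho_0$, we always have $\|g_\kappa-g^*\|_U\le\varrho_\kappa$. By Lemma \ref{list}(a),
\begin{equation}\label{drift}
\|\widehat g-g^*\|_U\le\varrho_\kappa+C_2\sum_{k\ge\kappa}\varrho_k\le(1+2C_2)\varrho_\kappa .
\end{equation}

Let $k<k_0$. Condition on the observations used before step $k$, and suppose that $\|g_k-g^*\|_U\le\varrho_k$. By Lemma \ref{list}(b), the list $\mathcal C=\mathcal C(g_k,\varrho_k)$ contains a function within $\varrho_k/8$ of $f$. Apply Lemma \ref{select} with equal weights and with $x$ defined by
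\[
\lambda_*(2\log|\mathcal C|+4x)=2^{N+k}\varrho_k^2/64=2^{N-k}/16 .
\]
Outside an event of probability at most $2e^{-x}$, a bound that is trivial if $x\le0$, we have $\|g_{k+1}-f\|_U\le\varrho_k/4$. Then $\|g_{k+1}-g^*\|_U\le\varrho_{k+1}$. Therefore $\PP(\kappa=k)\le C\exp(-c2^{N-k})$. From \eqref{drift},
\[
\E\|\widehat g-g^*\|_U^2\le C\varrho_{k_0}^2+C4^{-N}\sum_{l\ge1}4^le^{-c2^l}\le C(a^2+4^{-N}).
\]
Since $4^N>m/4$, the triangle inequality completes the proof. \qed

\section{Proofs of Lemmas \ref{metric} and \ref{list}}
For two local models $g$ and $g'$, let $S_i\subset U$ be the region between the graphs of $\gamma_i$ and $\gamma'_i$. Changing the signs one at a time gives
\begin{equation}\label{pointwise}
|g(u)-g'(u)|\le\max_s\,[P_s-P'_s]+\sum_i\ind_{S_i}(u)\max_{J\in\mathcal J_i}|J(u)|,
\end{equation}
where the jumps are those of $g$.

\textbf{The upper bound in Lemma \ref{metric}.} Put $\eta_i=\gamma'_i-\gamma_i$. The set $S_i$ has volume at most $C[\eta_i]$. On it, $|J(u)|\le\sum_k[J_k][\eta_i]^k$. Thus \eqref{pointwise} gives $\|g-g'\|_U\le CD(g,g')$.

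\textbf{The lower bound in Lemma \ref{metric}.} On the corner $\{1/2<s_iu_i\le1\text{ for all }i\}$, we have $g-g'=P_s-P'_s$. Equivalence of norms on polynomials gives $[P_s-P'_s]\le C\|g-g'\|_U$. Let $g''$ have the polynomials $P_s$ and the edges $\gamma'_i$. It follows that $\|g-g''\|_U\le C\|g-g'\|_U$.

Fix $i$ and $J=P_s-P_{s'}\in\mathcal J_i$. Let $V=\{u_{-i}:1/2<s_ju_j\le1\text{ for }j\ne i\}$. On the part of $S_i$ above $V$, only the $i$th sign differs, so $|g-g''|=|J|$. Substituting $u_i=\gamma_i+t\eta_i$, we obtain
\[
\|g-g''\|_U^2\ge c\int_V\int_0^1\Big(\sum_kJ_k\eta_i^kt^k\Big)^2|\eta_i|\,dt\,du_{-i}
\ge c\sum_k\int_VJ_k^2|\eta_i|^{2k+1}
\ge c\sum_k[J_k]^2[\eta_i]^{2k+1}.
\]
The second inequality is equivalence of norms on polynomials in $t$. For the third, normalize $[J_k]=[\eta_i]=1$ by homogeneity. The degrees are at most $r^2$, so these pairs form a compact set, on which the integral is continuous and positive. Hence $\omega_i([\eta_i])\le C\|g-g'\|_U$. \qed

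\textbf{Proof of Lemma \ref{list}.} A radial retraction is $2$-Lipschitz in any norm and fixes its ball. Every member of the list thus satisfies $[P'_s-P_s]\le2C_1\varrho$ and $[\gamma'_i-\gamma_i]\le2t_i$. Since $\omega_i(2t)\le2^{r+1/2}\omega_i(t)$, part (a) follows from Lemma \ref{metric}.

Suppose that $\|g^*-g\|_U\le\varrho$. Lemma \ref{metric} gives $[P^*_s-P_s]\le C_1\varrho$. It also gives $[\gamma^*_i-\gamma_i]\le t_i$, because this distance is at most $1$. The list therefore contains a model $g'$ with
\[
[P'_s-P^*_s]\le2\zeta C_1\varrho,\qquad[\gamma'_i-\gamma^*_i]\le2\zeta t_i .
\]
The region between $\gamma^*_i$ and $\gamma'_i$ has volume at most $C\zeta t_i$, and $|u_i-\gamma_i|\le2t_i$ on it. There, a jump $J^*$ of $g^*$ and the corresponding jump $J$ of $g$ satisfy
\[
|J^*(u)|\le|J(u)|+2C_1\varrho\le C\omega_i(t_i)t_i^{-1/2}+2C_1\varrho\le C\varrho\,t_i^{-1/2}.
\]
Applying \eqref{pointwise} to $g^*$ and $g'$ gives $\|g^*-g'\|_U\le C\sqrt\zeta\,\varrho$, with $C$ independent of $\zeta$. A small $\zeta$ proves (b). \qed

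\section{Proof of Theorem \ref{frontier}(i)}
We first record the geometry of a function $F\in\mathcal G(\beta,2M)$. This class contains $\mathcal G(\beta,M)$ and the half-differences of its elements.

Cover the torus by $O(1)$ balls of radius $1/(8M)$, and fix representations on the concentric balls of radius $1/(2M)$. Let $\Gamma$ be the union of the zero sets within the concentric balls of radius $1/(4M)$. It lies in a bounded number of curves of bounded length. Let $\mathcal E(F)$ be the set of cells for which $Q^*$ meets $\Gamma$. Two facts follow.
\begin{itemize}
\item[(G1)] For $\ell\ge h$, at most $C/\ell$ dyadic squares of side $\ell$ contain a cell of $\mathcal E(F)$.
\item[(G2)] The complement of these cells is a disjoint union of $O(1/h)$ dyadic squares $T$, of sides between $h$ and $\sqrt h$. On each, a polynomial with bounded coefficients satisfies $\|F-P\|_T^2\le C/n$.
\end{itemize}
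For (G2), take the maximal dyadic squares of side at most $\sqrt h$ that contain no cell of $\mathcal E(F)$ and are unions of cells. Their number is $O(1/h)$ by (G1). Taylor's formula bounds each squared error by $Ch^{\beta+1}$. Coefficients always refer to the monomials $z_T$.

The remaining cells are handled by the next lemma, proved in Section \ref{coverproof}.

\begin{lemma}\label{cover}
Let $F\in\mathcal G(\beta,2M)$ and $\lambda\in\{1,2,4,\dots\}$. Outside a set of area $\lessapprox\lambda/n$, every cell is covered by $O(\log^2n)$ of its tubes of thickness at least $\lambda\delta$. On each of these tubes, $F$ is uniformly within $C\delta$ of a polynomial of degree at most $r$ with bounded coefficients.
\end{lemma}

\textbf{The empirical coefficients.} Every block is the image of a square under a polynomial bijection of bounded degree and constant Jacobian. A polynomial $e$ of degree at most $r$ with $\|e\|_T=1$ therefore satisfies $\sup_T|e|\le C|T|^{-1/2}\le C\sqrt n$. It follows that
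\[
\E|Ye(X)\ind_T(X)|^k\le k!\,C^kn^{(k-2)/2},\qquad k\ge2 .
\]
There are polynomially many blocks. For $C_3$ large, Bernstein's inequality gives, with probability at least $1-n^{-2}$,
\begin{equation}\label{good}
\|\widehat P_T-\Pi_Tf\|_T\le\tau\quad\text{for every block }T .
\end{equation}
With the same probability, each $Q^*$ contains at most $Cnh^2$ observations. The output is bounded by $b$, so the exceptional events contribute a negligible risk. We now condition on a first half satisfying \eqref{good}.

\textbf{The tests.} If $Q\notin\mathcal E(f)$, a polynomial $P$ satisfies $\|f-P\|_{Q^*}\le Ch\delta\le\tau$. Then $\|\widehat P_T-P\|_T\le2\tau$ for every tube of $Q$, and
\[
\|\widehat P_Q-P\|_{Q^*}\le C\|\widehat P_Q-P\|_Q\le C\tau .
\]
For $C_4$ large, every flagged cell thus belongs to $\mathcal E(f)$.

Suppose that $Q$ is not $\lambda$-flagged. On each tube of Lemma \ref{cover}, we have $\|f-\widehat P_Q\|_T\le C\tau$. Also $\sup_Q|\widehat P_Q|\le C(1+\tau/h)\le C$. Summing over the tubes and the uncovered set yields
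\begin{equation}\label{unflagged}
\|f-\Pi_Qf\|_Q^2\le\|f-\widehat P_Q\|_Q^2\lessapprox\lambda/n .
\end{equation}

\textbf{The search.} Fix $\lambda$. A visited square of side $\ell$ that contains $N$ flagged cells is abandoned with probability at most $\exp(-N\lambda h/\ell)$. The expected number of flagged cells lost there is at most
\[
N\exp(-N\lambda h/\ell)\le\ell/(\lambda h).
\]
By (G1), only $O(1/\ell)$ squares of side $\ell$ are visited. Hence the search makes $\lessapprox\lambda/h$ tests and loses $\lessapprox1/(\lambda h)$ flagged cells in expectation.

Group the cells of $\mathcal E(f)$ by the largest $\lambda$ for which they are flagged, and apply \eqref{unflagged} with $2\lambda$. For cells that are never flagged, apply it with $\lambda=1$. We obtain
\begin{equation}\label{lost}
\E\sum_{\substack{Q\in\mathcal E(f)\\Q\text{ not retained}}}\|f-\Pi_Qf\|_Q^2\lessapprox\frac1{hn}+\sum_\lambda\frac1{\lambda h}\cdot\frac\lambda n\lessapprox n^{-\rho}.
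\end{equation}

\textbf{The running time.} For thickness $w=\lambda\delta\le h$, the number of polynomials $p$ is at most
\[
\prod_{k=1}^r\Big(1+\frac{2Ah^k}w\Big)\le\frac C\lambda\prod_{k=1}^r\frac{h^k}\delta\le\frac{C\delta\,n^{c(\rho)}}\lambda,
\]
by \eqref{scales}. Fix the angle, the length of $I$, the thickness and $p$. The corresponding tubes are disjoint and have area at least $h\delta$, so there are $O(nh^2)$ of them. All their empirical coefficients are computed in one pass over the observations in $Q^*$. Their Gram matrices are explicit integrals of polynomials. There are $O(\log n)$ possible lengths of $I$.

A test at level $\lambda$ therefore takes time $\lessapprox hn^{c(\rho)}/\lambda$, and the whole search takes time $\lessapprox n^{c(\rho)}$. At most $C/h$ cells are retained. The same count with $\lambda=1$ shows that the size of $\mathcal T$, and the number of pairs $(i,T)$ with $X_i\in T\in\mathcal T$, are $\lessapprox n^{c(\rho)}$. Each pair requires bounded time. Since $c(\rho)\ge1$, sorting the data and treating the dyadic squares fit within the same bound. The time limit is thus exceeded only on the exceptional events.

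\textbf{The combination.} We use the following bound from \cite[Theorem 1]{Vovk}. For any $m$ feature vectors in $[-1,1]^D$ and responses in $[-b,b]$, the cumulative squared loss of the forecaster of Section \ref{tubes} exceeds that of a linear predictor with coefficients $\theta$ by at most $|\theta|^2+Db^2\log(1+m)$. Clipping its predictions can only reduce its loss.

For $|y|\le b$, the function $t\mapsto\exp(-(y-t)^2/(8b^2))$ is concave on $[-b,b]$. By Jensen's inequality, the total weight of the blocks never increases. Each weight is therefore at most $|\mathcal T|$. Taking logarithms gives, for each $T\in\mathcal T$ and each polynomial $P$ with bounded coefficients,
\[
\sum_{i:X_i\in T}\big\{(\widetilde Y_i-\widehat f_i(X_i))^2-(\widetilde Y_i-P(X_i))^2\big\}\le C\log^2n .
\]
The function $\widehat f_i$ is independent of observation $i$, and $|\E(\widetilde Y_i\mid X_i)-f(X_i)|\le C/n$. Take expectations and average over $i$. Conditionally on $\mathcal T$, the output $\widehat f$ satisfies
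\begin{equation}\label{overlap}
\E\|\widehat f-f\|_T^2\le C\|P-f\|_T^2+C(\log n)^2/n .
\end{equation}

Sum \eqref{overlap} over three families: the squares of (G2); the cells of $\mathcal E(f)$ that were not retained, with $P=\Pi_Qf$; and the tubes of Lemma \ref{cover}, with $\lambda=1$, in the retained cells. There are $\lessapprox1/h$ blocks. They leave uncovered an area $\lessapprox1/(hn)$. Together with \eqref{lost}, this gives $R(\widehat f,f)\lessapprox n^{-\rho}$.

\textbf{The query procedure.} The query $\psi(x,y)=ye(x)\ind_T(x)$ has variance at most $1+\sigma^2$. Any valid answers therefore satisfy \eqref{good}. Run the same search, and query the coefficients of all blocks in $\mathcal T$. This uses $\lessapprox n^{c(\rho)}$ queries.

Choose $g\in\mathcal G(\beta,M)$ with $\|\widehat P_T-\Pi_Tg\|_T\le\tau$ for all $T\in\mathcal T$; the true image is one possible choice. Let $\mathcal A$ act as the identity on retained cells and as $\Pi_Q$ on every other cell $Q$. Output $\mathcal Ag$.

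For $F=(g-f)/2$ and $T\in\mathcal T$, we have $\|\Pi_TF\|_T\le\tau$, and hence
\[
\|F\|_T^2\le\tau^2+\inf_P\|F-P\|_T^2 .
\]
Use this on the squares of (G2) for $F$, and on the tubes of Lemma \ref{cover} in the retained cells of $\mathcal E(F)$. On the other cells of $\mathcal E(F)$, use $\|\mathcal AF\|_Q\le\tau$. Since $\mathcal A$ is a contraction on each cell, $\|\mathcal AF\|^2\lessapprox n^{-\rho}$. Finally, \eqref{lost} and Taylor's formula on the cells outside $\mathcal E(f)$ give $\E\|\mathcal Af-f\|^2\lessapprox n^{-\rho}$. The triangle inequality finishes the proof. \qed

\section{Proof of Lemma \ref{cover}}\label{coverproof}
Take a representation of $F$ around $Q$, and keep the functions $\phi_i$ that vanish somewhere in $Q^*$. There are at most $2M$ of them. One of the $2M+1$ coordinate systems therefore satisfies $|\partial_v\phi_i(x_Q)|\ge c(M)$ for all these $i$. For small $h$, their zero sets near $Q^*$ are graphs $v=\gamma_i(u)$ with bounded $C^\beta$ norms. Their Taylor polynomials $p_i$ of degree $r$ satisfy $|\gamma_i-p_i|\le C\delta$ on $[-h,h]$. Choose $A$ larger than their nonconstant coefficients; this bound depends only on $\beta$ and $M$. Add the polynomial $p_0=0$.

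Let $Z$ be the set of real parts of the roots of the nonzero differences $p_i-p_j$. It has bounded cardinality. Take the maximal dyadic intervals $I\subset[-h,h]$ with $\operatorname{dist}(I,Z)\ge5r|I|$, and keep those of length at least $\delta$. There are $O(\log n)$ of them, and they omit a set of length $O(\delta)$. Factoring a difference $H=p_i-p_j$ gives
\begin{equation}\label{slow}
|H(u')-H(u)|\le\big((1+\tfrac1{5r})^r-1\big)|H(u)|\le\tfrac14|H(u)|,\qquad u,u'\in I .
\end{equation}

Let $(u,v)\in Q$ with $u\in I$. Choose $i$ minimizing $\Delta=|v-p_i(u)|$; then $\Delta\le h$. For a large constant $C_5$, discard the points with $\Delta<C_5\lambda\delta$. Their area is $O(\lambda h\delta)$. For the other points, let $w$ be the largest allowed thickness not exceeding $\Delta/C_5$, so that $w\ge\lambda\delta$. Rounding coefficients toward zero gives an allowed polynomial $p$ with $|p_i-p_i(0)-p|\le rw$. Let $T$ be the strip with data $(I,w,p)$ that contains $(u,v)$.

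For $(u',v')\in T$ and every $j$, inequality \eqref{slow} and the choice of $i$ yield
\[
\big|(v'-p_j(u'))-(v-p_j(u))\big|\le(2r+1)w+\tfrac14|p_i(u)-p_j(u)|\le(2r+1)w+\tfrac12|v-p_j(u)| .
\]
If $C_5$ is large, then $|v'-p_j(u')|\ge\Delta/4>C\delta$. Thus $T$ meets no edge, and $F$ coincides on $T$ with one of the smooth functions of its representation. The Taylor polynomial of that function gives the required approximation.

For fixed $(i,I,w)$, only $O(1)$ strips occur, since $\Delta\le2C_5w$. Their total number is $O(\log^2n)$. Discarding those of area less than $h\delta$ loses an area $\lessapprox1/n$, and the remaining ones are tubes. \qed

\section{Proof of Theorem \ref{frontier}(ii)}
Put $w=n^{-\rho}$, $\ell=1/(nw)$ and $q=\lfloor\beta\rfloor+1\ge3$. Let $a_0,\dots,a_{q-1}$ be independent and uniform on $[-1,1]$. Define
\[
\gamma(u)=\frac12+\frac1{4q}\sum_{k<q}a_ku^k,\qquad
B_\gamma=\{(u,v):0\le u<1,\ \gamma(u)\le v<\gamma(u)+w\},\qquad f_\gamma=\ind_{B_\gamma}.
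\]
On a small ball, the periodic extension of $f_\gamma$ is described by at most four polynomial graphs and one vertical line. Hence $f_\gamma\in\mathcal G(\beta',M)$ for all $\beta'>1$, with $M$ depending only on $q$.

The next lemma says that a single test function detects very few of these bands. Its proof uses the Vandermonde change of variables familiar from Fourier restriction to curves \cite{Christ}.

\begin{lemma}\label{rare}
For every nonnegative $\varphi\in L^2([0,1]^2)$,
\[
\PP_\gamma\Big(\int_{B_\gamma}\varphi>\frac{\|\varphi\|}{2\sqrt n}\Big)\le C(\log n)^{2q}\,n^{-c(\rho)},\qquad C=C(q).
\]
\end{lemma}

\textbf{One query.} Let $\E_0$ and $\E_\gamma$ refer to the images $0$ and $f_\gamma$. Subtracting a constant from a query, we may assume $\E_0\psi=0$. With $\xi$ standard normal, set
\[
\varphi(x)=|\E\psi(x,1+\xi)-\E\psi(x,\xi)| .
\]
The $\chi^2$ divergence between $\mathcal N(0,1)$ and $\mathcal N(1,1)$ is $e-1$ in both directions. By Cauchy--Schwarz, $\varphi(x)^2\le(e-1)\E\psi(x,a+\xi)^2$ for both $a=0$ and $a=1$. Consequently,
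\[
\E_\gamma\psi^2\ge\frac{\|\varphi\|^2}{e-1},\qquad|\E_\gamma\psi|\le\int_{B_\gamma}\varphi .
\]
If $0$ is not a valid answer under $f_\gamma$, then $(n+1)(\E_\gamma\psi)^2>\E_\gamma\psi^2$. This implies the event in Lemma \ref{rare}.

\textbf{The whole procedure.} Under $f_\gamma$, let the oracle return $\E_0\psi$ whenever this is valid, and $\E_\gamma\psi$ otherwise. Fix the random seed of the procedure, and consider the run in which all answers are $\E_0\psi$. Its queries and its output $g$ do not depend on $\gamma$. Suppose that there are at most $n^{c(\rho)}(\log n)^{-2q-1}$ queries. By Lemma \ref{rare} and a union bound, this is also the run under $f_\gamma$, with probability $1-o(1)$ over $\gamma$.

If $\|g-f_\gamma\|^2<w/4$, then $\|g\|\le3\sqrt w/2$ and $\int_{B_\gamma}|g|\ge w/2$. Since $nw\to\infty$, this implies the event in Lemma \ref{rare} for $\varphi=|g|$. Its probability is $o(1)$. The squared error is therefore at least $w/4$ with probability at least $1/2$, uniformly in the seed. Averaging over the seed shows that some $f_\gamma$ has risk at least $w/8$. \qed

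\section{Proof of Lemma \ref{rare}}
We may assume $\|\varphi\|=1$, and we extend $\varphi$ by zero. Put
\[
\Phi(u)=\int_0^w\varphi(u,\gamma(u)+t)\,dt,\qquad
V(u_1,\dots,u_q)=\prod_{i<j}|u_i-u_j|,\qquad
Z=\int_{[0,1]^q}V\prod_{i=1}^q\Phi(u_i)^2\,du .
\]

\textbf{The upper bound for $\E Z$.} For distinct $u_i$, the vector $(\gamma(u_1),\dots,\gamma(u_q))$ has density at most $C/V$. Young's inequality gives
\[
\int_{\mathbb R}\Big(\int_0^w\varphi(u,v+t)\,dt\Big)^2dv\le w^2\int_{\mathbb R}\varphi(u,v)^2\,dv .
\]
The two factors $V$ cancel, and Fubini's theorem yields $\E Z\le Cw^{2q}$.

\textbf{The lower bound for $Z$.} Suppose that $\int_0^1\Phi>1/(2\sqrt n)$. By Cauchy--Schwarz, the integral of $\Phi$ over any set of length $\ell/16$ is at most $\sqrt{w\ell/16}=1/(4\sqrt n)$. The decreasing rearrangement $\Phi^*$ therefore satisfies $\int_{\ell/16}^1\Phi^*>1/(4\sqrt n)$. Since $\ell\ge1/n$, there is $s\in[\ell/16,1]$ with
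\[
\Phi^*(s)\ge\frac1{4s\sqrt n\,\log(16n)} .
\]
The set $\{\Phi\ge\Phi^*(s)\}$ has length at least $s$. Choosing points successively shows that its $q$-tuples with mutual distances at least $s/(4q)$ have measure at least $(s/2)^q$. Hence
\[
Z\ge c\,(n\log^2n)^{-q}s^{-2q+q+q(q-1)/2}\ge c\,(n\log^2n)^{-q}\ell^{q(q-3)/2},
\]
where the last step uses $q\ge3$.

Since $nw^2=w/\ell$, Markov's inequality bounds the probability in the lemma by
\[
C(\log n)^{2q}(nw^2)^q\ell^{-q(q-3)/2}=C(\log n)^{2q}\prod_{k=0}^{q-1}\frac w{\ell^k}=C(\log n)^{2q}n^{-c(\rho)} .
\]
This proves the lemma. \qed

\end{document}
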